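\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{nosep,leftmargin=*}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\OPT}{\mathtt{OPT}}
\newcommand{\ALG}{\mathtt{ALG}}
\newcommand{\RWF}{\textsf{RWF-}\phi}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wmax}{w_{\max}}

\title{Beyond the Harmonic Number: The Randomized Competitive Ratio of Weighted Paging Is $\ln k+\ln\ln k+O(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weighted paging with a cache of $k$ pages. For equal weights, the best randomized competitive ratio is the harmonic number $H_k$. For arbitrary weights, it was known only up to a constant factor. We determine it up to an additive constant. The ratio lies between $R_k$ and $R_k+e-1$, where $R_1=1$ and $R_{j+1}=R_j/(1-e^{-R_j})$, and the gap is at most $1+o(1)$ as $k$ grows. In particular, the ratio is $\ln k+\ln\ln k+O(1)$.

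Our algorithm does not round a fractional solution. It is the work function algorithm with the weight of each page discounted by a random factor that is drawn once. We treat the distribution of this factor as a reserve function and reduce competitiveness to a differential inequality with two boundary conditions. The least ratio for which a solution exists is marked by a double root of a characteristic equation, and the same differential equation governs the lower bound. The results extend to paging with penalties.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Paging is one of the problems from which competitive analysis grew \cite{ST85}. A cache holds $k$ pages, requests arrive one at a time, and a requested page that is absent must be fetched in place of another. When all pages cost the same to fetch, the optimal ratios are known exactly: $k$ for deterministic algorithms \cite{ST85} and $H_k=1+\frac12+\dots+\frac1k$ for randomized ones \cite{FKL91,MS91}.

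In \emph{weighted paging}, each page has its own fetching cost. This models caches that draw on sources of different speeds, and it is the $k$-server problem \cite{MMS90} on a star. Weights leave the deterministic ratio equal to $k$ \cite{CKPV91,Young94}. The randomized case resisted much longer, until Bansal, Buchbinder, and Naor \cite{BBN12} gave an $O(\log k)$-competitive algorithm. To the best of our knowledge, even the leading constant of the optimal ratio has remained open. There are two difficulties.
\begin{itemize}
\item \textit{The loss in rounding.} The algorithm of \cite{BBN12} and its successors \cite{ACER19,BCLLM18} maintain a fractional cache and convert it online into a distribution over actual caches. The conversion keeps the pages of each weight scale in balance, which takes extra fetches and multiplies the cost by a constant. Improving the fractional algorithm does not remove this factor.
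\item \textit{The price of weights.} The bound $H_k$ is not the right target, since weights already force the ratio $e/(e-1)>H_2$ when $k=2$ \cite{KMMO94}. The known bounds did not tell whether weights cost an additive term or a constant factor for large $k$.
\end{itemize}

\smallskip
We address both, and state our analysis in terms taken from online allocation with convex costs. Sang, Sun, and Tan \cite{SST26} let an algorithm optimize a pseudo-utility that is shaped by a \emph{reserve function}. They express competitiveness as a differential equation for that function and call its set of solutions the \emph{design space}. The design space becomes nonempty at the ratio where two roots of a characteristic equation merge. We show that weighted paging admits the same treatment, once the reserve function is read as a probability distribution.

\subsection{Our Contributions and Techniques}

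Let $\alpha^\star(k)$ be the optimal randomized ratio for weighted paging, and let
\begin{equation}\label{eq:R}
R_1=1,\qquad R_{j+1}=\frac{R_j}{1-e^{-R_j}} .
\end{equation}
Our main result (Theorem~\ref{thm:main}) is that $R_k\le\alpha^\star(k)\le R_k+e-1$ for every $k\ge2$, and that
\[
\ln k+\ln\ln k-o(1)\ \le\ \alpha^\star(k)\ \le\ \ln k+\ln\ln k+1+o(1).
\]
The leading constant is therefore $1$, and weights cost an additive $\ln\ln k+O(1)$ over ordinary paging. We do not determine the remaining additive constant. The upper bound is the main new contribution. The lower bound follows a known induction over rapidly growing scales \cite{KRR94,KMMO94}, which we prove in full because we need the exact recursion.

Two further results come with the analysis. First, pages may use different reserve functions from the same design space without affecting the guarantee. Second, if a request may be declined for a penalty, the optimal ratio is still $\ln k+\ln\ln k+O(1)$.

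Technically, the algorithm keeps a cache that minimizes the work function minus a random credit for each cached page. An exchange property shows that this takes a single swap per miss and no other movement, so there is nothing to round. Once all other credits are fixed, the requested page is missing only if its own credit lies below a threshold. This reduces the analysis to one dimension. The probability of a miss is then paid for by two quantities: the growth of the minimum, and the growth of the margins by which the cached pages hold their places. Balancing the two gives the differential inequality.

\subsection{Further Related Work}

\textit{Randomized paging.} The $H_k$-competitive algorithms for equal weights \cite{MS91,ACN00,BMN15} choose a random cache among those that minimize the work function, and \cite{BMN15} does so with random priorities. Our algorithm extends this principle to unequal weights. Irani \cite{Irani02} obtained $O(\log k)$ for two distinct weights. The exponential curve that solves our equation also appears in randomized ski rental \cite{KMMO94} and in the fractional algorithm of \cite{BBN12}. Retuning the latter already gives leading constant $1$ for the fractional relaxation; our contribution is to attain such a bound with actual caches. Recent work develops general minimax methods for online algorithms \cite{KMPS26} and narrows a similar gap between fractional and randomized algorithms in load balancing \cite{BK27}.

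\textit{Work functions.} The exchange property that we use is a form of the quasiconvexity of Koutsoupias and Papadimitriou \cite{KP95}. The description of offline schedules by matchings is a form of the flow formulation in \cite{CKPV91}. We include short proofs of what we need. The deterministic work function algorithm is $k$-competitive for weighted paging \cite{BK04}.

\textit{Perturbed optimization.} Following the minimizer of an objective with exponentially distributed perturbations is the method of Kalai and Vempala \cite{KV05}. Fixing all random values but one and integrating up to a threshold is familiar from the analysis of online matching \cite{DJK13}. In paging, the perturbation of a page must be bounded by its weight, since otherwise the minimizer may omit the requested page. Our margin potential pays for this truncation.

\section{Problem Formulation, Assumptions, and Preliminaries}

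\subsection{Problem Formulation}

There is a finite set $U$ of pages, and page $q$ has weight $w_q>0$. Let $\wmax$ be the largest weight. A \emph{cache} is a set of $k$ pages, and the initial cache is $C_0$. A \emph{swap} evicts one page and fetches another, at a cost equal to the weight of the fetched page. Requests $r_1,\dots,r_T\in U$ are revealed one at a time. After seeing $r_t$, the algorithm may make any number of swaps, after which $r_t$ must be in the cache.

Let $\ALG$ be the total cost of the algorithm, and let $\OPT$ be the least total cost of an offline schedule from $C_0$. A randomized algorithm is \emph{$\alpha$-competitive} if
\[
\E[\ALG]\le\alpha\cdot\OPT+\beta
\]
for all request sequences, where $\beta$ does not depend on the sequence. We write $\alpha^\star(k)$ for the infimum of all $\alpha$ such that an $\alpha$-competitive algorithm exists for every choice of pages and weights.

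\subsection{Assumptions}

The adversary is oblivious: it knows the algorithm but not its random choices. We assume $|U|>k\ge2$, since the other cases are trivial, and we place no restriction on the weights. For $q\in C$ and $x\notin C$, the cache $(C\setminus\{q\})\cup\{x\}$ is written $C-q+x$. We write $s_+=\max\{s,0\}$.

\subsection{Preliminaries}

\subsubsection{The work function}

The work function $W_t(C)$ measures the offline cost of serving the first $t$ requests and ending with cache $C$. We define it through a bipartite graph.
\begin{itemize}
\item The left vertices are the pages of $C_0$, placed at time $0$, and the requests $1,\dots,t$.
\item The right vertices are the requests $1,\dots,t$ and the pages of $C$. The latter are placed at time $t+1$ and are called \emph{terminals}.
\item Request $s$ is placed at time $s$ and has label $r_s$. Every other vertex is labeled by its own page.
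\item A left vertex is joined to each right vertex at a strictly later time. The edge costs $0$ if the labels agree, and otherwise it costs the weight of the right label.
\end{itemize}
Then $W_t(C)$ is the minimum cost of a perfect matching. An edge records two successive uses of one cache slot. The value $W_t(C)$ depends only on the first $t$ requests and can be computed in polynomial time.

\begin{lemma}[Properties of the Work Function]\label{lem:W}
The following hold for all caches $C$ and $D$.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item $W_0(C)=\sum_{q\in C\setminus C_0}w_q$. Moreover, $W_t(C-q+x)\le W_t(C)+w_x$ for $q\in C$ and $x\notin C$.
\item If $r_t\in C$, then $W_t(C)=W_{t-1}(C)$. Otherwise,
\[
W_t(C)=\min_{q\in C}\big\{W_{t-1}(C-q+r_t)+w_q\big\}.
\]
In both cases $W_t(C)\ge W_{t-1}(C)$.
\item For every $r\in D\setminus C$ there is an $x\in C\setminus D$ with
\[
W_t(C-x+r)+W_t(D-r+x)\le W_t(C)+W_t(D).
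\]
\item $\min_C W_T(C)\le\OPT$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:W}.

\subsubsection{Pseudo-cost minimization}

A \emph{reserve function} is a nondecreasing Lipschitz function $\phi:[0,1]\to[0,1]$ with $\phi(0)=0$ and $\phi(1)=1$. We extend it by $\phi(s)=1$ for $s>1$. Each page $q$ independently draws a number $u_q\in[0,1]$ with distribution function $\phi$. We think of $u_qw_q$ as the value of reserving a slot for $q$ until its next request. The \emph{pseudo-cost} of a cache is
\begin{equation}\label{eq:G}
G_t(C)=W_t(C)-\sum_{q\in C}u_qw_q .
\end{equation}
On a miss, Algorithm~\ref{alg:main} makes the swap that leads to the least pseudo-cost. It runs in time polynomial in $k$ and $t$ per request.

\begin{algorithm}[t]
\caption{Randomized work function algorithm ($\RWF$)}\label{alg:main}
\DontPrintSemicolon
\textbf{Inputs:} the weights and a reserve function $\phi$.\;
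\textbf{Initialize:} draw $u_q\sim\phi$ independently for each page $q$.\;
\While{a request $r_t$ arrives}{
\eIf{$r_t\in C_{t-1}$}{$C_t=C_{t-1}$.\;}{
Choose $x\in C_{t-1}$ minimizing $W_{t-1}(C_{t-1}-x+r_t)+u_xw_x$.\;
$C_t=C_{t-1}-x+r_t$.\;}
}
\end{algorithm}

\subsubsection{An ODE condition for $\alpha$-competitiveness}

\begin{lemma}[Sufficiency]\label{lem:ode}
Let $0<\lambda\le\alpha$. Suppose that the reserve function $\phi$ satisfies
\begin{equation}\label{eq:ode}
\phi'(s)\ \le\ \lambda\,\phi(s)+\frac{\alpha-\lambda}{k+1}\qquad\text{for almost every } s\in[0,1].
\end{equation}
Then $\RWF$ satisfies $\E[\ALG]\le\alpha\cdot\OPT+3\alpha k\wmax$.
\end{lemma}

We prove Lemma~\ref{lem:ode} in Appendix~\ref{app:ode}. To see where \eqref{eq:ode} comes from, consider a request for a page of weight $w$ and fix the draws of all other pages. There is a threshold $\theta$ such that the request misses with probability at most $\phi(\theta)$. In expectation, the request raises the minimum pseudo-cost by $w\int_0^\theta\phi$. These increases add up to at most $\OPT$ plus a constant.

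The request also raises the margin by which the page holds its place in the cache, by at least $w\int_0^\theta(1-\phi)$ in expectation. Margins shrink only when the minimum rises, and only for the $k$ cached pages. These gains therefore add up to at most $k\cdot\OPT$ plus a constant. Hence $\phi'\le a\phi+b(1-\phi)$ gives the ratio $a+kb$. This is \eqref{eq:ode} with $\lambda=a-b$.

\section{The Design Space and the Optimal Ratio}

We first view \eqref{eq:ode} as an eigenvalue problem. We then state the lower bound, describe the solutions, and compare the two bounds.

\subsection{Connecting Weighted Paging to an Eigenvalue Problem}

A reserve function must climb from $0$ to $1$ over the unit interval, while \eqref{eq:ode} limits its slope. This is possible only for certain pairs $(\alpha,\lambda)$.

\begin{definition}[Design Space]
For $0<\lambda\le\alpha$, the design space $\cS(\alpha,\lambda)$ is the set of reserve functions that satisfy \eqref{eq:ode}.
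\end{definition}

\noindent\textbf{Notation.} For $\lambda>0$, let
\[
z(\lambda)=\frac{e^\lambda-1}{\lambda},\qquad
\chi_k(\lambda)=\lambda+\frac{k+1}{z(\lambda)},\qquad
\alpha_k=\min_{\lambda>0}\chi_k(\lambda).
\]
We call $\chi_k(\lambda)=\alpha$ the \emph{characteristic equation}. In this notation, recursion \eqref{eq:R} reads $R_{j+1}=R_j+1/z(R_j)$.

\subsection{Characterizing the Design Space: Existence, Boundaries, and Near-Optimality}

\subsubsection{The lower bound and the existence of designs}

\begin{theorem}[Lower Bound]\label{thm:lower}
For every $\epsilon>0$ there are weights on $k+1$ pages for which no randomized algorithm is $(R_k-\epsilon)$-competitive.
\end{theorem}

The proof is in Appendix~\ref{app:lower}. The recursion can be read from the equation behind \eqref{eq:ode}. Suppose that a set of light pages forces the ratio $R_j$, and add one much heavier page and one slot. The algorithm can stop paying for the light pages by evicting the heavy one. Let $\phi(s)$ be the probability that it has done so when the offline cost of the light requests reaches a fraction $s$ of the heavy weight. Its cost then grows at rate $\phi'+R_j(1-\phi)$. Setting this rate equal to $R_{j+1}$ gives
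\[
\phi'=R_j\,\phi+(R_{j+1}-R_j),\qquad \phi(0)=0,\qquad\phi(1)=1,
\]
which is solvable exactly when $R_{j+1}-R_j=1/z(R_j)$.

\begin{theorem}[Existence of $\alpha_k$-Competitive Designs]\label{thm:design}
The set $\cS(\alpha,\lambda)$ is nonempty if and only if $\chi_k(\lambda)\le\alpha$. The characteristic equation has no positive root for $\alpha<\alpha_k$, a double root $\lambda_\star$ for $\alpha=\alpha_k$, and two positive roots for $\alpha_k<\alpha<k+1$. In particular, $\RWF$ is $\alpha_k$-competitive for
\[
\phi(s)=\frac{e^{\lambda_\star s}-1}{e^{\lambda_\star}-1}.
\]
\end{theorem}

\subsubsection{The boundaries of the design space}

Solving \eqref{eq:ode} with equality forward from $s=0$, or backward from $s=1$, gives the two extreme designs.

\begin{proposition}[Extremal Designs]\label{prop:bounds}
Let $\chi_k(\lambda)\le\alpha$ and $b=(\alpha-\lambda)/(k+1)$. The functions
\[
\phi_{\rm ub}(s)=\min\Big\{1,\ \frac b\lambda\big(e^{\lambda s}-1\big)\Big\},\qquad
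\phi_{\rm lb}(s)=\max\Big\{0,\ \Big(1+\frac b\lambda\Big)e^{-\lambda(1-s)}-\frac b\lambda\Big\}
\]
belong to $\cS(\alpha,\lambda)$, and every member $\phi$ satisfies $\phi_{\rm lb}\le\phi\le\phi_{\rm ub}$. If $\chi_k(\lambda)=\alpha$, the two functions coincide. Otherwise $\cS(\alpha,\lambda)$ is infinite.
\end{proposition}

Theorem~\ref{thm:design} and Proposition~\ref{prop:bounds} are proved in Appendix~\ref{app:design}.

\subsubsection{Comparing the two bounds}

Unlike the condition in \cite{SST26}, ours is only shown to be sufficient. However, the two bounds are built from the same term. The lower bound adds $1/z(R_j)$ for each new page, and the upper bound adds $k+1$ copies of $1/z(\lambda)$ to $\lambda$. Taking $\lambda=R_k$ shows that little is lost.

\begin{theorem}[The Ratio of Weighted Paging]\label{thm:main}
For every $k\ge2$,
\[
R_k\ \le\ \alpha^\star(k)\ \le\ \alpha_k\ \le\ R_k+e-1 .
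\]
As $k\to\infty$, we have $R_k=\ln k+\ln\ln k+o(1)$ and $\alpha_k\le R_k+1+o(1)$.
\end{theorem}

The proof is in Appendix~\ref{app:main}. As an example, $H_{10}\approx2.93$, $R_{10}\approx3.40$, and $\alpha_{10}\approx4.69$.

\section{Applications of the Design Space}

\subsection{Page-Specific Reserve Functions}

The analysis of a request uses only the reserve function of the requested page. This gives the following statement, whose proof is part of Appendix~\ref{app:ode}.

\begin{corollary}[Mixed Designs]\label{cor:mix}
Fix $\alpha$ and $\lambda$ with $\chi_k(\lambda)\le\alpha$. Suppose that each page $q$ independently draws $u_q$ from its own function $\phi_q\in\cS(\alpha,\lambda)$, chosen before any draws are made. Then Algorithm~\ref{alg:main} is $\alpha$-competitive.
\end{corollary}

For instance, pages predicted to be popular may use $\phi_{\rm lb}$, which gives the stochastically largest credits, and the other pages may use $\phi_{\rm ub}$. The guarantee holds however poor the predictions are.

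\subsection{Extension: Weighted Paging with Penalties}

Suppose that request $t$ comes with a penalty $\pi_t\ge0$. The algorithm may now leave $r_t$ outside the cache, in which case it pays $\pi_t$. The benchmark $\OPT$ is the least total of fetching costs and penalties. Ratios of order $\log k$ are known for such models \cite{BBN10,EILN15}.

We extend the work function by joining the two copies of each request $s$ with an edge of cost $\pi_s$. On a miss, the algorithm chooses $x$ as before. It makes the swap if
\begin{equation}\label{eq:penrule}
G_{t-1}(C_{t-1}-x+r_t)\le G_{t-1}(C_{t-1})+\pi_t ,
\end{equation}
and otherwise it pays the penalty.

\begin{theorem}[Paging with Penalties]\label{thm:pen}
For $\phi\in\cS(\alpha,\lambda)$, this algorithm has expected fetching cost at most $\alpha\cdot\OPT+3\alpha k\wmax$, and it always pays at most $\OPT+k\wmax$ in penalties. The optimal randomized ratio for weighted paging with penalties lies in $[R_k,\alpha_k+1]$, and hence equals $\ln k+\ln\ln k+O(1)$.
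\end{theorem}

The proof is in Appendix~\ref{app:pen}.

\section{Conclusions and Future Work}

We determined the randomized competitive ratio of weighted paging up to an additive constant smaller than $2$. The algorithm follows a randomly perturbed work function, and the choice of perturbation reduces to an eigenvalue problem. The same equation produces the lower bound, which explains the term $\ln\ln k$.

Several questions remain. The first is whether $\alpha^\star(k)=R_k$. Our lower bound treats each weight scale with its own rate $\lambda=R_j$, whereas our algorithm uses one rate for all pages. The second is whether the same ratio can be reached with memory that depends only on $k$, since our algorithm uses the whole history. The third is how far random perturbations of the work function extend to the $k$-server problem beyond stars, where the exchange property still holds.

\appendix

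\section{Proofs for the ODE Condition}

\subsection{Proof of Lemma~\ref{lem:W}}\label{app:W}

A perfect matching always exists: chain one initial page through all requests to a terminal, and match the other initial pages to the other terminals.

\emph{(W1).} At $t=0$, a terminal in $C\setminus C_0$ costs its weight however it is matched, and the other terminals can be matched for free. For the inequality, take an optimal matching for $C$ and relabel the terminal $q$ as $x$. Only the edge into that terminal changes, and its new cost is at most $w_x$.

\emph{(W2).} The left copy of request $t$ is adjacent only to terminals. Suppose that it is matched to the terminal $q$. Delete these two vertices, and regard the right copy of request $t$ as a terminal with label $r_t$.

If $r_t\notin C$, what remains is the graph that defines $W_{t-1}(C-q+r_t)$, and the deleted edge costs $w_q$. Minimizing over $q$ gives the formula.

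If $r_t\in C$, we may assume that $q=r_t$. Indeed, suppose that $q\ne r_t$ and that the terminal $r_t$ is matched to $v$. These two edges cost at least $w_q$. Matching request $t$ to $r_t$ and $v$ to $q$ instead costs at most $w_q$. With $q=r_t$, the deleted edge is free and the remaining graph defines $W_{t-1}(C)$.

Finally, (W1) gives $W_{t-1}(C)\le W_{t-1}(C-q+r_t)+w_q$ when $r_t\notin C$. Hence $W_t\ge W_{t-1}$.

\emph{(W3).} Take optimal matchings $\mu_C$ and $\mu_D$, viewed in one graph with terminal set $C\cup D$. Both cover every vertex other than the terminals in $C\setminus D$ and $D\setminus C$. The terminal $r$ is covered only by $\mu_D$, so it is an endpoint of an alternating path in the symmetric difference.

Starting from $r$, the path enters left vertices by edges of $\mu_D$ and right vertices by edges of $\mu_C$. It cannot end at a left vertex, since both matchings cover all of those. It therefore ends at a right vertex covered only by $\mu_C$, that is, at a terminal $x\in C\setminus D$. Exchanging the edges of the path between the two matchings gives perfect matchings for $C-x+r$ and $D-r+x$ with the same total cost.

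\emph{(W4).} Let $D_t$ be the cache of an offline schedule when it serves request $t$, with $D_0=C_0$. Since $r_t\in D_t$, (W2) gives $W_t(D_t)=W_{t-1}(D_t)$. By (W1), this is at most $W_{t-1}(D_{t-1})$ plus the cost of the swaps in step $t$. As $W_0(C_0)=0$, induction shows that $W_T(D_T)$ is at most the cost of the schedule. \qed

\subsection{Proof of Lemma~\ref{lem:ode} and Corollary~\ref{cor:mix}}\label{app:ode}

Fix the request sequence. Define the minimum pseudo-cost, the \emph{margin} of a page, and the total margin by
\[
\Psi_t=\min_C G_t(C),\qquad
M_t(q)=\min_{C\not\ni q}G_t(C)-\Psi_t,\qquad
M_t=\sum_{q\in U}M_t(q).
\]
Margins are nonnegative. By (W2), $G_t\ge G_{t-1}$. Property (W3) also holds for $G_t$, because the credits on the two sides of the inequality are equal.

In step $t$, write $r=r_t$, $w=w_r$, and $u=u_r$. Let $\Delta\Psi=\Psi_t-\Psi_{t-1}$ and $\Delta M=M_t-M_{t-1}$. Put
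\[
P=\min_{C\ni r}G_{t-1}(C)+uw,\qquad
Q=\min_{C\not\ni r}G_{t-1}(C),\qquad
\theta=\frac{P-Q}{w}.
\]
The work function is not random, and the credit of $r$ cancels in $P$. Hence \emph{$P$, $Q$, and $\theta$ do not depend on $u$}. By definition,
\begin{equation}\label{eq:before}
\Psi_{t-1}=\min\{P-uw,\ Q\},\qquad M_{t-1}(r)=w\,(u-\theta)_+ .
\end{equation}

On caches that contain $r$, we have $G_t=G_{t-1}$. For a cache $C$ without $r$, let $q$ attain the minimum in (W2). Then
\begin{equation}\label{eq:without}
G_t(C)=G_{t-1}(C-q+r)+(1-u_q)w_q+uw\ \ge\ P ,
\end{equation}
where we used $u_q\le1$. Consequently,
\begin{equation}\label{eq:after}
\Psi_t=P-uw,\qquad M_t(r)\ge uw,\qquad \Delta\Psi=w\,(\theta-u)_+ .
\end{equation}

\begin{lemma}[The Cache Is a Global Minimizer]\label{lem:inv}
For every $t$, we have $G_t(C_t)=\Psi_t$. Request $t$ is a miss only if $u\le\theta$.
\end{lemma}

\begin{proof}
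By (W1),
\[
G_0(C)-G_0(C_0)=\sum_{q\in C\setminus C_0}(1-u_q)w_q+\sum_{q\in C_0\setminus C}u_qw_q\ge0 ,
\]
so $C_0$ minimizes $G_0$. Suppose that $C=C_{t-1}$ minimizes $G_{t-1}$. If $r\in C$, then $G_t(C)=G_{t-1}(C)$. Since $G_t\ge G_{t-1}$, the cache $C$ also minimizes $G_t$.

Now let $r\notin C$. Then $Q=\Psi_{t-1}\le P-uw$, which says that $u\le\theta$. Choose a cache $D\ni r$ with $G_{t-1}(D)=P-uw$. By (W3), some $x\in C\setminus D$ satisfies
\[
G_{t-1}(C-x+r)+G_{t-1}(D-r+x)\le G_{t-1}(C)+G_{t-1}(D).
\]
Since $G_{t-1}(D-r+x)\ge G_{t-1}(C)$, it follows that $G_{t-1}(C-x+r)\le P-uw$.

The quantity that Algorithm~\ref{alg:main} minimizes over $x$ differs from $G_{t-1}(C-x+r)$ by a term independent of $x$. Hence $G_t(C_t)=G_{t-1}(C_t)=P-uw=\Psi_t$.
\end{proof}

\begin{lemma}[Margins]\label{lem:margin}
For every outcome of the draws, $0\le M_t\le2k\wmax$ and
\[
\Delta M+k\,\Delta\Psi\ \ge\ w\min\{\theta_+,u\}.
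\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inv}, $M_t(q)=0$ for $q\notin C_t$. For $q\in C_t$, take any $x\notin C_t$. By (W1), $G_t(C_t-q+x)\le\Psi_t+w_x+u_qw_q$. Hence $M_t(q)\le2\wmax$, which proves the first claim.

Since $G_t\ge G_{t-1}$, every page satisfies $M_t(q)-M_{t-1}(q)\ge-\Delta\Psi$. For $q\notin C_{t-1}$, the difference is nonnegative because $M_{t-1}(q)=0$. As $|C_{t-1}|=k$ and $\Delta\Psi\ge0$,
\begin{equation}\label{eq:others}
\Delta M+k\,\Delta\Psi\ \ge\ M_t(r)-M_{t-1}(r).
\end{equation}
If $\theta\ge0$, then by \eqref{eq:before} and \eqref{eq:after} the right side is at least $uw-w(u-\theta)_+=w\min\{\theta,u\}$. If $\theta<0$, then $\Delta\Psi=0$, so no margin decreases and the right side is nonnegative.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ode} and Corollary~\ref{cor:mix}]
Let $b=(\alpha-\lambda)/(k+1)\ge0$ and $a=\lambda+b$, so that $a+kb=\alpha$. Let $\phi$ be the reserve function of the page $r$ requested in step $t$. Inequality \eqref{eq:ode} becomes
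\begin{equation}\label{eq:ab}
\phi'\le a\,\phi+b\,(1-\phi).
\end{equation}
It holds almost everywhere on $[0,\infty)$, since $\phi$ is constant beyond $1$.

Condition on the draws of all pages other than $r$, and let $\E_u$ denote expectation over $u$. The threshold $\theta$ is now fixed. By \eqref{eq:after} and Lemma~\ref{lem:margin},
\[
\E_u[\Delta\Psi]=w\int_0^{\theta_+}\phi(s)\,ds,\qquad
\E_u[\Delta M+k\,\Delta\Psi]\ge w\int_0^{\theta_+}\big(1-\phi(s)\big)\,ds .
\]
The algorithm pays $w$ on a miss and nothing on a hit. By Lemma~\ref{lem:inv}, its expected cost in this step is at most $w\,\phi(\theta_+)$. Integrating \eqref{eq:ab} over $[0,\theta_+]$ gives
\[
w\,\phi(\theta_+)\ \le\ a\,\E_u[\Delta\Psi]+b\,\E_u[\Delta M+k\,\Delta\Psi]\ =\ \alpha\,\E_u[\Delta\Psi]+b\,\E_u[\Delta M].
\]
Remove the conditioning and sum over $t$ to obtain
\[
\E[\ALG]\le\alpha\,\E[\Psi_T-\Psi_0]+b\,\E[M_T-M_0].
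\]
By (W4), $\Psi_T\le\OPT$. Also $\Psi_0=G_0(C_0)\ge-k\wmax$ and $M_T-M_0\le2k\wmax$. Since $b\le\alpha$, we conclude that $\E[\ALG]\le\alpha\cdot\OPT+3\alpha k\wmax$. The argument allows a different $\phi$ for each page, so it proves the corollary as well.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower} (Lower Bound)}\label{app:lower}

Let the pages be $0,1,\dots,k$, with $w_0=1$. Exactly one page is absent at any moment, and we call it the \emph{hole}. A strategy is \emph{$j$-confined} if its hole always lies in $\{0,\dots,j\}$.

A \emph{$j$-block} is a random request sequence over $\{0,\dots,j\}$ whose distribution has finite support. For $c,d>0$, it has \emph{type $(c,d)$} if the following two conditions hold.
\begin{enumerate}[label=(\roman*)]
\item Every deterministic $j$-confined online strategy pays at least $c$ in expectation, from any initial hole in $\{0,\dots,j\}$.
\item The block can be served offline at expected cost at most $d$ by a $j$-confined schedule that starts and ends with the hole at page $0$.
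\end{enumerate}
\smallskip
These conditions involve only the weights $w_0,\dots,w_j$.

\begin{lemma}\label{lem:step}
Let $1\le j<k$, and suppose that there is a $j$-block of type $(c,d)$. Put $\rho=c/d$. For every sufficiently large integer weight $w=w_{j+1}$ there is a $(j+1)$-block of type $(c',d')$, where
\[
\lim_{w\to\infty}\frac{c'}{d'}=\frac{\rho}{1-e^{-\rho}} .
\]
\end{lemma}

\begin{proof}
Let $\gamma=c/w<1$ and $n=w^2$. Play independent copies of the $j$-block, which we call \emph{rounds}. After each round, stop with probability $\gamma$, and stop in any case after $n$ rounds. Then request page $j+1$. Let $N$ be the number of rounds. Let $L$ be the maximum length of a $j$-block times $\max_{i\le j}w_i$. Note that $L$ does not depend on $w$.

\emph{Online cost.} Fix a deterministic $(j+1)$-confined strategy. We may tell it where the rounds begin. Say that it \emph{buys} at the first moment when page $j+1$ is the hole, possibly at the start, and let $B$ be the event that it buys. On $B$ it later pays $w$ to fetch that page, because the last request is for $j+1$.

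Let $Y_i$ indicate that round $i$ is played and that the strategy has not bought before this round. Let $K_i$ be its cost in round $i$ before it buys, with $K_i=0$ when $Y_i=0$.

Fix a history up to the start of round $i$ with $Y_i=1$. Consider the strategy that imitates ours until ours is about to evict page $j+1$. From then on, it serves each miss by evicting another page of $\{0,\dots,j\}$. This strategy is online and $j$-confined. It pays at most $K_i$ if ours does not buy in round $i$, and at most $K_i+L$ if ours does. Applying (i) and summing over $i$ gives
\begin{equation}\label{eq:rent}
\E\sum_iK_i\ \ge\ c\sum_i\E[Y_i]-L\Pr[B].
\end{equation}

If the strategy never buys, then either $N=n$, or $Y_i=1$ and $N=i$ for some $i<n$. The decision to stop after round $i$ is independent of the past. Hence
\begin{equation}\label{eq:nobuy}
1-\Pr[B]\ \le\ \gamma\sum_i\E[Y_i]+(1-\gamma)^{n-1}.
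\end{equation}
The expected cost is at least $\E\sum_iK_i+w\Pr[B]$. By \eqref{eq:rent}, \eqref{eq:nobuy}, and $c=\gamma w$, this is at least
\[
c':=w-L-w(1-\gamma)^{n-1}.
\]
Since $\gamma n=cw\to\infty$, we have $c'/w\to1$.

\emph{Offline cost.} If $Nd\le w$, keep page $j+1$ in the cache and serve each round as in (ii). The contents of the rounds are independent of $N$, so the expected cost given $N$ is at most $Nd$. If $Nd>w$, fetch page $0$ and evict page $j+1$ at the start, and reverse this swap at the final request. This costs $1+w$. Both schedules start and end with the hole at page $0$, so we may take
\[
d'=1+\E\min\{Nd,\,w\}.
\]
As $w\to\infty$, the variable $\gamma N$ converges in distribution to a standard exponential variable $X$. Since $Nd/w=\gamma N/\rho$,
\[
\frac{d'}{w}\ \longrightarrow\ \E\min\Big\{\frac X\rho,\,1\Big\}=\int_0^1e^{-\rho s}\,ds=\frac{1-e^{-\rho}}{\rho}.
\]
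This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The fixed sequence $(0,1)$ is a $1$-block of type $(w_1,1+w_1)$. Indeed, a $1$-confined strategy has its hole at page $1$ after the first request, so it pays $w_1$ for the second. The ratio $w_1/(1+w_1)$ tends to $R_1=1$ as $w_1\to\infty$.

The map $\rho\mapsto\rho/(1-e^{-\rho})$ is continuous. By Lemma~\ref{lem:step} and induction, there are weights and a $k$-block of type $(c,d)$ with $c/d>R_k-\epsilon$.

Concatenate $m$ independent copies of this block. Every strategy is $k$-confined, so every deterministic algorithm pays at least $mc$ in expectation. The same holds for a randomized algorithm, by conditioning on its random choices. Offline, we first move the hole to page $0$, which gives $\E[\OPT]\le md+\wmax$. An $\alpha$-competitive algorithm therefore satisfies $mc\le\alpha(md+\wmax)+\beta$ for every $m$. Letting $m\to\infty$ yields $\alpha\ge c/d>R_k-\epsilon$.
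\end{proof}

\section{Proofs Related to the Design Space}

\subsection{Proof of Theorem~\ref{thm:design} and Proposition~\ref{prop:bounds}}\label{app:design}

Let $b=(\alpha-\lambda)/(k+1)$. The condition $\chi_k(\lambda)\le\alpha$ is equivalent to $b\,z(\lambda)\ge1$.

If $\phi\in\cS(\alpha,\lambda)$, then \eqref{eq:ode} shows that $e^{-\lambda s}(\phi(s)+b/\lambda)$ is nonincreasing on $[0,1]$. Comparing its value at $s$ with its values at $1$ and at $0$ gives
\[
\Big(1+\frac b\lambda\Big)e^{-\lambda(1-s)}-\frac b\lambda\ \le\ \phi(s)\ \le\ \frac b\lambda\big(e^{\lambda s}-1\big).
\]
Thus $\phi_{\rm lb}\le\phi\le\phi_{\rm ub}$. At $s=1$, the right inequality reads $1\le b\,z(\lambda)$.

Conversely, suppose that $b\,z(\lambda)\ge1$. Then $\phi_{\rm ub}(1)=1$ and $\phi_{\rm lb}(0)=0$, so both are reserve functions. Each satisfies \eqref{eq:ode} with equality where it is not truncated, and each has derivative zero elsewhere. Hence both lie in $\cS(\alpha,\lambda)$.

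If $b\,z(\lambda)=1$, both functions equal $(e^{\lambda s}-1)/(e^\lambda-1)$. If $b\,z(\lambda)>1$, then $\phi_{\rm lb}$ vanishes near $0$, while $\phi_{\rm ub}$ is positive on $(0,1]$. Their convex combinations are then distinct members of $\cS(\alpha,\lambda)$.

It remains to count the roots. We have $1/z(\lambda)=\frac\lambda2\coth\frac\lambda2-\frac\lambda2$, and
\[
(y\coth y)''=\frac{2(y\coth y-1)}{\sinh^2y}>0\qquad(y>0).
\]
So $\chi_k''>0$. As $\lambda\to0$, the function $\chi_k$ tends to $k+1$ and its slope tends to $(1-k)/2<0$. As $\lambda\to\infty$, it tends to infinity. It therefore has a unique minimizer $\lambda_\star>0$, and the statements about the roots follow. The last claim of Theorem~\ref{thm:design} is Lemma~\ref{lem:ode} for the pair $(\alpha_k,\lambda_\star)$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

Theorems~\ref{thm:lower} and~\ref{thm:design} give $R_k\le\alpha^\star(k)\le\alpha_k$. Write $z_j=z(R_j)$. Then $R_{j+1}-R_j=1/z_j$, and
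\begin{equation}\label{eq:gap}
\alpha_k\le\chi_k(R_k)=R_k+\frac{k+1}{z_k}.
\end{equation}

Since $z(\lambda)=\int_0^1e^{\lambda s}\,ds$, both $z$ and $\ln z$ are convex. Hence
\[
g(\lambda):=\frac{z'(\lambda)}{z(\lambda)}=\frac1{1-e^{-\lambda}}-\frac1\lambda
\]
is nondecreasing. It satisfies $g(1)=1/(e-1)$ and tends to $1$ as $\lambda\to\infty$, so $g\le1$. By convexity of $z$, and because $R_j\ge1$,
\[
z_{j+1}-z_j\ \ge\ \frac{z'(R_j)}{z_j}=g(R_j)\ \ge\ \frac1{e-1}.
\]
As $z_1=e-1\ge2/(e-1)$, we obtain $z_k\ge(k+1)/(e-1)$. By \eqref{eq:gap}, $\alpha_k\le R_k+e-1$.

For the asymptotics, note that $z_j\to\infty$. Hence $R_j\to\infty$ and $g(R_j)\to1$. Convexity and $g\le1$ also give
\[
z_{j+1}-z_j\ \le\ \frac{z'(R_{j+1})}{z_j}\ \le\ \frac{z_{j+1}}{z_j}\ \le\ e^{1/z_j}\ \longrightarrow\ 1 .
\]
Thus $z_{j+1}-z_j\to1$, and so $z_k=(1+o(1))k$. By \eqref{eq:gap}, $\alpha_k\le R_k+1+o(1)$.

Finally, taking logarithms in $(e^{R_k}-1)/R_k=(1+o(1))k$ gives $R_k-\ln R_k=\ln k+o(1)$. This implies $R_k=(1+o(1))\ln k$, and then $R_k=\ln k+\ln\ln k+o(1)$. \qed

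\section{Proof of Theorem~\ref{thm:pen} (Penalties)}\label{app:pen}

\emph{The work function.} The proofs of (W1) and (W3) are unaffected by the new edges. In (W2) there is one new possibility: the two copies of request $t$ may be matched to each other, for a total cost of $W_{t-1}(C)+\pi_t$. So $W_t(C)=W_{t-1}(C)$ still holds when $r_t\in C$. When $r_t\notin C$,
\[
W_t(C)=\min\Big\{W_{t-1}(C)+\pi_t,\ \min_{q\in C}\big\{W_{t-1}(C-q+r_t)+w_q\big\}\Big\}.
\]
Monotonicity in $t$ follows as before. So does (W4), using $W_t(D_t)\le W_{t-1}(D_t)+\pi_t$ when the offline schedule pays the penalty.

\emph{The invariant.} Keep the notation of Appendix~\ref{app:ode} and write $\pi=\pi_t$. Equation \eqref{eq:before} is unchanged. The calculation in \eqref{eq:without} now gives
\begin{equation}\label{eq:pen}
\min\{P,\,Q+\pi\}\ \le\ \min_{C\not\ni r}G_t(C)\ \le\ Q+\pi .
\end{equation}
Hence $\Psi_t=\min\{P-uw,\ Q+\pi\}$.

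Suppose that $C_{t-1}$ minimizes $G_{t-1}$. On a hit, it also minimizes $G_t$. On a miss, the proof of Lemma~\ref{lem:inv} shows that $u\le\theta$ and that the two sides of \eqref{eq:penrule} are $P-uw$ and $Q+\pi$. The algorithm chooses the smaller side, and its new cache has pseudo-cost at most that value. So $C_t$ minimizes $G_t$.

If the algorithm pays the penalty, then $\Delta\Psi=\pi$. Its penalties therefore total at most $\Psi_T-\Psi_0\le\OPT+k\wmax$.

\emph{The fetching cost.} The bound $M_t\le2k\wmax$ and inequality \eqref{eq:others} hold as before. Condition on the draws of all pages other than $r$. If $\theta\le0$, a fetch has probability zero, $\Delta\Psi=0$, and $\Delta M\ge0$.

Now let $\theta>0$ and put $\theta'=(\theta-\pi/w)_+$. By \eqref{eq:penrule}, a fetch occurs only if $\theta'\le u\le\theta$. From \eqref{eq:before} and \eqref{eq:pen},
\[
\Delta\Psi=w\big[(\theta-u)_+-(\theta'-u)_+\big],\qquad M_t(r)\ge w\,(u-\theta')_+ .
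\]
Together with \eqref{eq:before} and \eqref{eq:others}, these give
\[
\E_u[\Delta\Psi]=w\int_{\theta'}^{\theta}\phi(s)\,ds,\qquad
\E_u[\Delta M+k\,\Delta\Psi]\ge w\int_{\theta'}^{\theta}\big(1-\phi(s)\big)\,ds .
\]
The expected fetching cost is at most $w(\phi(\theta)-\phi(\theta'))$. Integrating \eqref{eq:ab} over $[\theta',\theta]$ bounds it by $\alpha\,\E_u[\Delta\Psi]+b\,\E_u[\Delta M]$. Summing over $t$ as in Appendix~\ref{app:ode} proves the bound on the fetching cost. With $\alpha=\alpha_k$, the total cost has competitive ratio at most $\alpha_k+1$.

\emph{The lower bound.} Set every penalty to $2\wmax$. Instead of paying a penalty, an algorithm can fetch the requested page and undo the swap at the next step, at no greater cost. An $\alpha$-competitive algorithm with penalties thus yields one without them, since allowing penalties cannot increase $\OPT$. Theorem~\ref{thm:lower} gives the lower bound $R_k$. \qed

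\end{document}
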